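\documentclass[11pt,leqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumptions}
\newtheorem{notation}[theorem]{Notations}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}\newcommand{\E}{\mathbb E}
\newcommand{\Sp}{\mathbb S^2}\newcommand{\HH}{\mathbb H}\newcommand{\X}{\mathcal X}
\newcommand{\G}{\mathbf G}\newcommand{\W}{\mathbf W}\newcommand{\RR}{\mathbf R}
\newcommand{\T}{\mathbf T}\newcommand{\TH}{\mathbf\Theta}\newcommand{\one}{\mathbf 1}
\newcommand{\Tr}{\operatorname{Tr}}\newcommand{\Curl}{\operatorname{Curl}}
\renewcommand{\Im}{\operatorname{Im}}\renewcommand{\Re}{\operatorname{Re}}
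\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\title[From Maxwell's equations to radiative transfer]{Electromagnetic Scattering by a Random Cluster of Resonant Particles: from Maxwell's Equations to Radiative Transfer}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study time-harmonic electromagnetic scattering by a random cluster of particles, such as hybrid dielectric--plasmonic dimers, when the diameter $L$ of the cluster tends to infinity and the number of particles is proportional to $L^2$. The particles may have any shape and may be resonant, bi-anisotropic, absorbing or lossless. Neither their scattering strength nor the optical thickness of the cluster is assumed small.

We prove that the far field is the sum of a deterministic forward peak, governed by Foldy's effective medium, and a speckle pattern. The speckle is asymptotically a circular Gaussian. Its Stokes parameters are self-averaging and converge to the solution of the vector radiative transfer equation. The convergence holds at a fixed frequency, in the mean with respect to the direction of incidence.

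The proof adds an artificial absorption to the particles, continues analytically from the strongly absorbing case, and removes the absorption by a deterministic trace inequality. It requires no uniform bound on the inverse of the Foldy--Lax system.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and the main results}

\subsection{Background and motivation}

Foldy \cite{Foldy} and Lax \cite{Lax} described the wave scattered by many particles through a linear system for the fields that excite them. They argued that in a random cluster the mean field propagates in an effective medium, and that the energy it loses by scattering reappears as incoherent radiation. The mathematical theory of the first statement is well developed for particles that are small and closely packed on the scale of the wavelength; see for instance \cite{FOT,AZ,CS}, and \cite{Milton} for the range of effective tensors that one may hope to reach. In those regimes the incoherent radiation disappears in the limit.

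Cao, Ghandriche and Sini \cite{CGS} recently derived the Foldy--Lax system of a cluster of hybrid dielectric--plasmonic dimers. They invert it under a smallness condition on the coupling, and they formally deduce a bi-anisotropic constitutive law. Their work leaves open the question that motivates it: \emph{what is the macroscopic behavior of a large cluster of resonant particles when multiple scattering is not a small perturbation?}

For a disordered cluster that is many wavelengths across, the expected answer is not a constitutive law. It is the radiative transfer equation for the Stokes parameters \cite{Chandra}, which underlies much of atmospheric optics, remote sensing and astrophysics. This equation has been obtained from Maxwell's equations by keeping the ladder diagrams and discarding the others \cite{Twersky,Mish}, and by multiscale expansions for continuous media \cite{RPK}. These derivations are formal. So is the usual argument that the scattered field is a Gaussian speckle \cite{Goodman}.

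Rigorous kinetic limits are known for other wave equations. For weak random potentials, the linear Boltzmann equation was derived from the Schr\"odinger equation by Spohn \cite{Spohn} for short times and by Erd\H os and Yau \cite{EY} for all times. See \cite{Chen} for self-averaging and \cite{LS} for lattice waves. The closest results to ours are those of Eng and Erd\H os \cite{EE} and Mikkelsen \cite{Mik}. They treat the low-density limit of the time-dependent scalar Schr\"odinger equation, for the averaged phase space density and for a sufficiently small single-obstacle potential.

The present problem has two further difficulties. A resonant particle is not a small perturbation, and at a fixed real frequency a lossless cluster may have arbitrarily narrow resonances. Long-lived states are indeed seen numerically even at low density \cite{SS}.

The objective of this paper is to derive radiative transfer from the Maxwell system, for general passive particles and any optical thickness, together with the law of the speckle. To our knowledge, no such derivation was available, even for point dipoles.

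\subsection{Main results}

We take the wave number equal to $1$ and write $u=(E,H)\in\C^6$. With a polarization density $p$, the Maxwell system reads
\[
(\mathcal M-1)u=p,\qquad \mathcal M(E,H):=(i\Curl H,\,-i\Curl E).
\]
Its outgoing solution is $\Gamma*p$, where $\Gamma=(\mathcal M^2+\mathcal M)\Phi I_6-\delta I_6$ and $\Phi(x)=e^{i|x|}/(4\pi|x|)$. For $\omega\in\Sp$, let $\Pi(\omega)$ be the orthogonal projector of $\C^6$ onto $\{(e,\omega\times e):e\cdot\omega=0\}$. The symbol of $\mathcal M^2+\mathcal M$ at $\omega$ is $2\Pi(\omega)$. Hence, with $\hat x=x/|x|$,
\begin{equation}\label{green}
\Gamma(x)=\frac{e^{i|x|}}{2\pi|x|}\big(\Pi(\hat x)+O(|x|^{-1})\big),\qquad
\frac{\Gamma(x)-\Gamma(-x)^*}{2i}=\frac1{8\pi^2}\int_{\Sp}e^{i\omega\cdot x}\Pi(\omega)\,d\omega .
\end{equation}

Fix a ball $B$ of radius $a$ centered at $0$, and let $\HH=L^2(B;\C^6)$. Define $b(\omega):\C^6\to\HH$ and $J:\HH\to\HH$ by
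\[
(b(\omega)v)(y)=e^{i\omega\cdot y}\Pi(\omega)v,\qquad J=\frac1{8\pi^2}\int_{\Sp}b(\omega)b(\omega)^*\,d\omega .
\]
A \emph{particle} in $B$ is described by an operator $\Theta$ on $\HH$: when it is excited by a field $u$, its scattered field outside $B$ is $\Gamma*\Theta u$. It is \emph{passive} if
\begin{equation}\label{passive}
\Im\Theta:=\frac{\Theta-\Theta^*}{2i}\ \ge\ \Theta^*J\Theta ,
\end{equation}
and \emph{lossless} if equality holds. This says that the power drawn from the exciting field is at least the radiated power. Section \ref{app} shows that penetrable particles and point dipoles are of this form, with $\Theta$ of trace class.

\begin{assumption}\label{ass}
The following data do not depend on $L$, except for the rule in (3).
\begin{enumerate}
\item \emph{Particles.} The types $\tau$ range over a probability space $(\mathcal T,\mu)$. The operators $\Theta_\tau$ are measurable in $\tau$, passive, and uniformly bounded in trace norm.
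\item \emph{Positions.} The density $\rho$ is a Borel function with $0\le\rho\le\rho_0$ and compact support in $\{|x|<R_0\}$. The pairs $(x_j,\tau_j)$ form a Poisson process of intensity $L^2\rho(x)\,dx\,\mu(d\tau)$. The $j$-th particle is centered at $z_j=Lx_j$.
\item \emph{No overlap.} Some particles are deleted, so that the remaining centers are at mutual distance at least $3a$. Any rule is allowed for which the expected number of deletions is $o(L^2)$.
\end{enumerate}
\end{assumption}

For example, deleting every particle that has a neighbor within distance $3a$ removes $O(L)$ particles on average.

For $|x|\ge3a$, let $G(x)$ be the operator on $\HH$ with kernel $\Gamma(x+y-y')$. The scattering of the plane wave $e^{i\theta\cdot x}\Pi(\theta)v$ by the remaining particles is described exactly by the Foldy--Lax system
\begin{equation}\label{FL}
p_j=\Theta_{\tau_j}\Big(e^{i\theta\cdot z_j}b(\theta)v+\sum_{i\ne j}G(z_j-z_i)p_i\Big).
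\end{equation}
The scattered field at $r\omega$ is $L\,r^{-1}e^{ir}\big(A_L(\omega,\theta)v+O(r^{-1})\big)$ as $r\to\infty$, where
\[
A_L(\omega,\theta)v:=\frac1{2\pi L}\sum_je^{-i\omega\cdot z_j}b(\omega)^*p_j .
\]
The $6\times6$ matrix $A_L$ is the normalized far field of the cluster.

\begin{notation}\label{not}
We write $\E_\mu$ for the average over the types.
\begin{enumerate}
\item The far field of one particle and the mean forward response are
\[
F_\tau(\omega,\theta)=\frac1{2\pi}b(\omega)^*\Theta_\tau b(\theta),\qquad \Lambda(\omega)=2\pi\,\E_\mu F_\tau(\omega,\omega).
\]
\item The coherent propagator $U(r)=U(y+r\omega,y)$, $r>0$, solves
\[
U'(r)=i\rho(y+r\omega)\Lambda(\omega)U(r),\qquad U(0)=\Pi(\omega).
\]
We set $U_+(x,\omega)=\lim_{r\to\infty}U(x+r\omega,x)$, $U_-(x,\omega)=\lim_{r\to\infty}U(x,x-r\omega)$ and $U_\infty=U_+U_-$.
\item The forward peak is $D_L[Y]$, where $Y(y,\theta)=i\big(\Pi(\theta)-U_\infty(y,\theta)\big)$ for $y\in\theta^\perp$ and
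\[
D_L[Y](\omega,\theta):=\frac L{2\pi}\,\one_{\omega\cdot\theta>1/2}\int_{\theta^\perp}e^{-iL\omega\cdot y}\,Y(y,\theta)\,dy .
\]
\item For an incident coherency matrix $X$ (for instance $X=vv^*$), the diffuse intensity $I(x,\omega)=\Pi(\omega)I(x,\omega)\Pi(\omega)$ solves the \emph{vector radiative transfer equation}
\begin{equation}\label{RTE}
\begin{aligned}
\omega\cdot\nabla_xI={}&i\rho\,(\Lambda I-I\Lambda^*)+\rho\int_{\Sp}\E_\mu\big[F_\tau(\omega,\omega')I(x,\omega')F_\tau(\omega,\omega')^*\big]d\omega'+Q_1,\\
Q_1(x,\omega):={}&\rho(x)\,\E_\mu\big[F_\tau(\omega,\theta)\,U_-(x,\theta)XU_-(x,\theta)^*\,F_\tau(\omega,\theta)^*\big],
\end{aligned}
\end{equation}
with no incoming diffuse radiation. The outgoing intensity is
\[
\Sigma(\omega,\theta)[X]:=\int_{\omega^\perp}I(y+R_0\omega,\omega)\,dy .
\]
\item $\mathcal G(\omega,\theta)$ is the centered circular Gaussian matrix with $\E[\mathcal GX\mathcal G^*]=\Sigma(\omega,\theta)[X]$ for all $X$.
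\end{enumerate}
\end{notation}

\begin{theorem}\label{main}
Under Assumptions \ref{ass}, the system \eqref{FL} is uniquely solvable. As $L\to\infty$, the difference $S_L:=A_L-D_L[Y]$ has the following properties.
\begin{enumerate}
\item Its expectation $\E S_L$ tends to $0$ in $L^2(\Sp\times\Sp)$.
\item For every continuous $\Psi$ on $\Sp\times\Sp\times\C^{6\times6}$ with $|\Psi(\omega,\theta,A)|\le C(1+|A|^2)$,
\begin{equation}\label{concl}
\int_{\Sp}\E\,\Big|\int_{\Sp}\Psi\big(\omega,\theta,S_L(\omega,\theta)\big)\,d\omega-\int_{\Sp}\E\,\Psi\big(\omega,\theta,\mathcal G(\omega,\theta)\big)\,d\omega\Big|\,d\theta\ \longrightarrow\ 0 .
\end{equation}
\end{enumerate}
In particular, for every continuous $\varphi$ and every $X$,
\begin{equation}\label{stokes}
\int_{\Sp}\varphi(\omega)\,S_L(\omega,\theta)XS_L(\omega,\theta)^*\,d\omega\ \longrightarrow\ \int_{\Sp}\varphi(\omega)\,\Sigma(\omega,\theta)[X]\,d\omega
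\end{equation}
in $L^1$ with respect to the random cluster and to $\theta$.
\end{theorem}

\begin{remark}
The left side of \eqref{stokes} is the reading of a detector of fixed aperture, for one cluster and one incident wave. It is not an ensemble average. The peak $D_L[Y]$ has angular width $1/L$, so $S_L$ may be replaced by $A_L$ if the aperture avoids the forward direction.
\end{remark}

\section{Discussion of the results and possible applications}

\subsection*{Regime of validity}
The number density is of order $1/L$, so the mean free path is comparable to the diameter of the cluster. Their ratio is arbitrary, since $\rho$ may be arbitrarily large. Reciprocity is not required. This is the classical regime of radiative transfer. It differs from the regime of \cite{CGS}, where the cluster has the size of a wavelength, and we make no claim about negative effective parameters there.

The theorem gives no rate of convergence. Apart from the symmetric case below, it does not exclude a set of exceptional incident directions whose measure tends to zero. It also does not resolve the coherent backscattering cone, whose angular width is $1/L$.

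\subsection*{Clusters of hybrid dimers}
The theorem applies to the dimers of \cite{CGS} as penetrable bodies, with no dipole approximation. It also applies to their dipole model, once radiation damping is included in the polarizability.

\begin{corollary}\label{cor}
\begin{enumerate}
\item Let $\mathcal P_\tau\in\C^{6\times6}$ satisfy $\Im\mathcal P_\tau\ge\frac1{6\pi}\mathcal P_\tau^*\mathcal P_\tau$. Then Theorem \ref{main} holds for the dipole system
\begin{equation}\label{dip}
q_j=\mathcal P_{\tau_j}\Big(e^{i\theta\cdot z_j}\Pi(\theta)v+\sum_{i\ne j}\Gamma(z_j-z_i)q_i\Big),
\end{equation}
with $F_\tau(\omega,\theta)=\frac1{2\pi}\Pi(\omega)\mathcal P_\tau\Pi(\theta)$ and $\Lambda(\omega)=\Pi(\omega)(\E_\mu\mathcal P_\tau)\Pi(\omega)$.
\item For lossless particles and $v=\Pi(\theta)v$,
\[
\int_{\Sp}\Tr\Sigma(\omega,\theta)[vv^*]\,d\omega=\int_{\theta^\perp}\big(|v|^2-|U_\infty(y,\theta)v|^2\big)\,dy .
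\]
\item If $\rho$ is radial and the law of the cluster, including the orientations and deletions, is invariant under rotations, then the integrand in \eqref{concl} tends to zero for every $\theta$.
\end{enumerate}
\end{corollary}

The equation for $U$ is the geometrical optics equation of the bi-anisotropic medium whose susceptibility is the number density times $\E_\mu\mathcal P_\tau$. This is the form of law proposed in \cite{CGS}. Thus, in our regime, that law gives the mean far field. By (2), however, it misses all the energy that lossless particles remove from the beam. This energy is carried by the speckle, which no deterministic medium reproduces.

\subsection*{Method of proof}
We replace $\Theta^{-1}$ by $\Theta^{-1}-is$. For large $\Re s$ the multiple scattering series converges, and each of its terms has an explicit limit. The selection of the ladder diagrams in this step is the classical one \cite{Twersky,Mish,Spohn,EY}. Passivity bounds the solution for all $\Re s>0$, so the result extends to this half-plane by analyticity. Finally, Proposition \ref{remove} compares $s>0$ with $s=0$: a narrow resonance may be very large inside the cluster, but it changes the scattering operator only by a bounded operator of rank one.

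Analytic continuation in a spectral parameter and rank inequalities are familiar in random matrix theory \cite{BS}. The Foldy--Lax matrix was studied heuristically from that viewpoint in \cite{SG}.

Section \ref{sec3} contains the a-priori estimates, and Section \ref{sec4} analyzes the terms of the series. The main results are proved in Section \ref{sec5}. Section \ref{app} constructs $\Theta$ for the particles mentioned above.

\section{Some preliminaries and a-priori estimates}\label{sec3}

Inner products are linear in the second variable. We write $\|\cdot\|$ for the operator norm and $\|\cdot\|_q$ for the Schatten norms. Hilbert--Schmidt operators are identified with their kernels.

It is convenient to start from a larger Poisson process $\{\xi_j=(x_j,t_j,\tau_j)\}$ on
\[
\X=\{|x|<R_0\}\times[0,\rho_0]\times\mathcal T,
\]
of intensity $L^2d\xi$, where $d\xi=dx\,dt\,\mu(d\tau)$. The points with $t_j\le\rho(x_j)$ form the process of Assumptions \ref{ass}. We denote by $\mathcal J$ the set of those that are not deleted.

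\subsection{The radiative transfer equation}
Let $\X^*=\bigsqcup_{\ell\ge1}\X^\ell$ be the space of paths, with the product measures. For a path $(\xi_1,\dots,\xi_\ell)$, let $\omega_i$ be the direction of $x_{i+1}-x_i$. Define
\begin{equation}\label{Z}
Z(\omega,\theta;\xi_1,\dots,\xi_\ell)=U_+(x_\ell,\omega)F_{\tau_\ell}(\omega,\omega_{\ell-1})\frac{U(x_\ell,x_{\ell-1})}{|x_\ell-x_{\ell-1}|}\cdots\frac{U(x_2,x_1)}{|x_2-x_1|}F_{\tau_1}(\omega_1,\theta)U_-(x_1,\theta)
\end{equation}
if $t_i\le\rho(x_i)$ for all $i$, and $Z=0$ otherwise. For $\ell=1$ the middle factor is $F_{\tau_1}(\omega,\theta)$.

\begin{proposition}\label{rte}
Equation \eqref{RTE} has a unique mild solution that is integrable on $\{|x|<R_0\}\times\Sp$, and $\Sigma[X]=\int_{\X^*}ZXZ^*$. Moreover,
\[
\int_{\Sp}\int_{\X^\ell}|Z|^2\le C(1-c)^\ell ,
\]
where $C,c>0$ depend only on $a,R_0,\rho_0$ and a bound for $\|\Theta_\tau\|$.
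\end{proposition}

\begin{proof}
By \eqref{passive},
\begin{equation}\label{optical}
2\Im\Lambda(\omega)\ge\int_{\Sp}\E_\mu\big[F_\tau(\omega',\omega)^*F_\tau(\omega',\omega)\big]d\omega' .
\end{equation}
For an emission density $Q=\Pi Q\Pi$, put
\[
I_Q(x,\omega)=\int_0^\infty U(x,x-r\omega)\,Q(x-r\omega,\omega)\,U(x,x-r\omega)^*\,dr ,
\]
and let $\mathcal KQ$ be the integral term of \eqref{RTE} evaluated at $I_Q$. A mild solution is, by definition, $I=I_Q$ with $Q=Q_1+\mathcal KQ$.

Let $Q\ge0$. Along a ray, the derivative of $\Tr UQU^*$ is $-2\rho\Tr(\Im\Lambda\;UQU^*)$. Together with \eqref{optical}, this gives
\begin{equation}\label{balance}
\iint\Tr\mathcal KQ\le\iint\Tr\big(Q-U_+QU_+^*\big)\le(1-c)\iint\Tr Q,
\end{equation}
with $c=\exp(-4R_0\rho_0\sup\|\Lambda\|)$. So $\mathcal K$ is a strict contraction on Hermitian densities in the integrated trace norm, and $Q=\sum_{\ell\ge1}\mathcal K^{\ell-1}Q_1$. Finally $\Sigma[X]=\int U_+QU_+^*\,dx$. Since $dr\,d\omega'=dx'/|x-x'|^2$, the $\ell$-th term of this series is $\int_{\X^\ell}ZXZ^*$.
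\end{proof}

\subsection{Artificial absorption}
For $\Re s>0$, or $s=0$, define
\[
\Theta_{\tau,s}=\Theta_\tau(1-is\Theta_\tau)^{-1}.
\]
The inverse exists because $\Im\Theta_\tau\ge0$ and $\Im(i/s)>0$. For real $s\ge0$ it has norm at most $1$. If $p=\Theta_{\tau,s}u$, then $p=\Theta_\tau(u+isp)$, and \eqref{passive} gives
\begin{equation}\label{passives}
\Im\langle u,p\rangle\ge\langle p,Jp\rangle+\Re s\,\|p\|^2 .
\end{equation}
Thus $\Theta_{\tau,s}$ is passive, and $\|\Theta_{\tau,s}\|\le1/\Re s$. A subscript $s$ on $Y$ or $Z$ means that $\Theta_\tau$ is replaced by $\Theta_{\tau,s}$.

On $\bigoplus_{j\in\mathcal J}\HH$, let $\TH_s$ be block diagonal with blocks $\Theta_{\tau_j,s}$. Let $\G$ have the blocks $G(z_j-z_i)$ off the diagonal and zero on it. For $g\in L^2(\Sp;\C^6)$, put
\[
(\W g)_j=(8\pi^2)^{-1/2}\int_{\Sp}e^{i\omega\cdot z_j}b(\omega)g(\omega)\,d\omega .
\]
By \eqref{green}, $\Im\G+\operatorname{diag}(J)=\W\W^*$. We define
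\[
\RR(s)=(1-\TH_s\G)^{-1}\TH_s,\qquad \T(s)=\W^*\RR(s)\W,\qquad A_L(s)=\frac{4\pi}L\,\T(s).
\]
The kernel of $A_L(0)$ is the far field $A_L$.

\begin{proposition}\label{ward}
For $\Re s>0$ or $s=0$, the operator $\RR=\RR(s)$ exists, is of trace class, and
\begin{equation}\label{ward1}
\Im\RR\ge\RR^*(\W\W^*+\Re s)\RR,\qquad \|\T(s)\|\le1 .
\end{equation}
For $\Re s>0$ we also have
\begin{equation}\label{ward2}
\Im\RR\ge\RR(\W\W^*+\Re s)\RR^*,\qquad\|\RR\|\le(\Re s)^{-1},\qquad\|\W^*\RR\|\le(\Re s)^{-1/2}.
\end{equation}
\end{proposition}

\begin{proof}
If $p=\TH_s(f+\G p)$, summing \eqref{passives} over the particles gives
\begin{equation}\label{energy}
\Im\langle f,p\rangle\ge\|\W^*p\|^2+\Re s\,\|p\|^2 .
\end{equation}
Since $\TH_s\G$ is compact, existence follows from uniqueness. Let $f=0$. If $\Re s>0$, then $p=0$ by \eqref{energy}.

If $s=0$, then $\W^*p=0$. By Rellich's lemma \cite{CK}, the sum of the fields $u_j$ radiated by the $p_j$ vanishes outside the balls. Near the $j$-th ball, $u_j$ therefore agrees with $-\sum_{i\ne j}u_i$, which is a free solution across this ball. So $u_j$ extends to an entire radiating solution, and it vanishes outside its ball. Hence $\G p=0$ and $p=0$.

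Now \eqref{energy} gives the first inequality in \eqref{ward1} and the three norm bounds. For $\Re s>0$, the operator $\mathbf D=\W\W^*+\Re s$ is invertible, and $\Im\RR\ge\RR^*\mathbf D\RR$ says that $1+2i\mathbf D^{1/2}\RR\mathbf D^{1/2}$ is a contraction. Its adjoint is a contraction too, which is the first inequality in \eqref{ward2}.
\end{proof}

The next inequality is deterministic. It is the reason why narrow resonances need not be estimated.

\begin{proposition}\label{remove}
For every real $s>0$,
\[
\|\T(0)-\T(s)\|_2^2\le20\,s\,\Tr\Im\RR(s).
\]
\end{proposition}

\begin{proof}
Write $\RR=\RR(s)$ and $h=\Tr\Im\RR$. By \eqref{ward2}, $s\|\RR\|_2^2\le h$ and $\|\RR\W\|_2^2\le h$. Let $\mathbf Q$ be the spectral projector of $\RR^*\RR$ on $(1/(4s^2),\infty)$. Its rank is at most $4s^2\|\RR\|_2^2\le4sh$.

For an incident density $g$, put $p=\RR(0)\W g$ and $p_s=\RR\W g$. The two systems give $p=p_s-is\RR p$. Suppose that $\mathbf Qp=0$. Then $\|s\RR p\|\le\|p\|/2$, so that $\|p\|\le2\|p_s\|$ and
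\[
\|(\T(0)-\T(s))g\|=s\|\W^*\RR p\|\le2\sqrt s\,\|\RR\W g\| .
\]
The subspace of such $g$ thus contributes at most $4sh$ to the squared Hilbert--Schmidt norm. Its orthogonal complement has dimension at most $4sh$, and there we use $\|\T(0)-\T(s)\|\le2$.
\end{proof}

\subsection{Schatten estimates and truncation}
For a random operator $\mathbf X$, set
\[
\tn{\mathbf X}_q=\big(L^{-2}\,\E\|\mathbf X\|_q^q\big)^{1/q}.
\]
These norms satisfy the H\"older and interpolation inequalities.

Let $\kappa$ be smooth, equal to $0$ near the origin and to $1$ for $|x|\ge a$. Define $G^\sharp(x)$ for all $x$ as the operator with kernel $(\kappa\Gamma)(x+y-y')$. Then $G^\sharp=G$ for $|x|\ge3a$, and $\|G^\sharp(x)\|_2\le C/(1+|x|)$. Let $\G^\sharp$ and $\W^\sharp$ be built like $\G$ and $\W$, using $G^\sharp$ and all the points of the process on $\X$. After extension by zero, $\G=\one_{\mathcal J}\G^\sharp\one_{\mathcal J}$ and $\W=\one_{\mathcal J}\W^\sharp$. In products with these operators, $\TH_s$ may be taken on all the points.

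We now remove the short flights and smooth the density. Fix $\chi\in C_c^\infty(\{|x|<2\})$ with $0\le\chi\le1$ and $\chi=1$ on the unit ball. For $\varepsilon>0$ put
\[
K(x,y)=\chi_\varepsilon(x-y)\,G^\sharp(L(x-y)),\qquad\chi_\varepsilon(x)=1-\chi(x/\varepsilon).
\]
Let $\rho'\in C_c^\infty(\{|x|<R_0\})$ with $0\le\rho'\le\rho_0$, and let $\mathcal J'=\{j:t_j\le\rho'(x_j)\}$. Define
\[
\G'=\big(K(x_j,x_i)\big)_{j,i\in\mathcal J'},\qquad\W'=\one_{\mathcal J'}\W^\sharp .
\]
By \emph{removing the truncation} we mean letting $\varepsilon\to0$ and $\rho'\to\rho$ in $L^1$, after $L\to\infty$.

\begin{proposition}\label{schatten}
For $2\le q<\infty$, the norms $\tn\cdot_q$ of $\G,\G',\W,\W'$ are bounded uniformly in $L\ge1$, $\varepsilon$ and $\rho'$. Moreover,
\[
\limsup_{L\to\infty}\big(\tn{\G-\G'}_q+\tn{\W-\W'}_q\big)
\]
tends to zero when the truncation is removed.
\end{proposition}

\begin{proof}
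We use two known estimates. The first is the matrix Rosenthal inequality \cite{MJCFT}: for independent positive trace class operators $\mathbf Y_j$ and an integer $r\ge2$,
\begin{equation}\label{ros}
\E\Tr\Big(\sum\mathbf Y_j\Big)^r\le C_r\Big(\Tr\Big(\sum\E\mathbf Y_j\Big)^r+\sum\E\Tr\mathbf Y_j^r\Big).
\end{equation}
It is stated there for matrices, with constants independent of the dimension. It passes to our setting by approximation, and to Poisson sums by conditioning on the number of points. The second is the Agmon--H\"ormander bound \cite{AH}: for balls $B_R$ with $R\ge1$,
\begin{equation}\label{ah}
\|\Phi*f\|_{L^2(B_R)}\le CR\,\|f\|_{L^2}\quad(\operatorname{supp}f\subset B_R),\qquad
\Big\|\int_{\Sp}e^{i\omega\cdot x}g\,d\omega\Big\|_{L^2(B_R)}^2\le CR\,\|g\|^2 .
\end{equation}

\emph{Bound for $\W^\sharp$.} The centers $z_j$ have density $\rho_0/L$ in a ball of radius $R_0L$. The operator $\W^{\sharp*}\W^\sharp$ is a Poisson sum of positive terms, each of trace $\Tr J$. Its mean has norm $O(1)$ by \eqref{ah}, and trace $O(L^2)$. So \eqref{ros} bounds $\tn{\W^\sharp}_{2r}$.

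\emph{Bound for $\G^\sharp$.} The squared Hilbert--Schmidt norm of a row or column is a Poisson sum of bounded terms. Its mean is at most
\begin{equation}\label{row}
\frac CL\int_{|z|<2R_0L}\frac{dz}{(1+|z|)^2}\le C,
\end{equation}
so all its moments are bounded. Let $\mathbf K$ be the integral operator with kernel $G^\sharp(L(x-y))$ on $L^2(\X,L^2d\xi;\HH)$. By \eqref{row}, $\|\mathbf K\|_2^2\le CL^2$. Since $(\Delta+1)(\kappa\Phi)$ has compact support, $\kappa\Gamma=\Phi*\psi_1+\psi_2$ with $\psi_1,\psi_2\in C_c^\infty$. Hence $\|\mathbf K\|\le C$ by \eqref{ah}, and $\|\mathbf K\|_{2r}^{2r}\le C_rL^2$.

Color the points red or blue by fair coins. As $\G^\sharp$ has zero diagonal, it is $4$ times the average of its red--blue block over the colorings. The two colors are independent Poisson processes. Apply \eqref{ros} to the red rows, conditionally on the blue points. This replaces the sum over red points by an integral, at the cost of the row norms. Apply it again to the blue columns of the resulting operator. We obtain
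\[
\E\|\G^\sharp\|_{2r}^{2r}\le C_r\big(\|\mathbf K\|_{2r}^{2r}+L^2\big)\le C_rL^2 .
\]
The case $q=2$ is \eqref{row}, and the other exponents follow by interpolation.

\emph{Truncation.} Multiplying the blocks by $\chi((x_j-x_i)/\varepsilon)$ amounts to an integral of conjugations by diagonal unitary operators, against a measure whose total variation does not depend on $\varepsilon$. This gives the uniform bounds for $\G'$.

The blocks changed by $\chi_\varepsilon$ contribute at most $C\varepsilon$ to $\tn{\G-\G'}_2^2$, as in \eqref{row}. Also $\E|\mathcal J\triangle\mathcal J'|\le L^2\|\rho-\rho'\|_{L^1}+o(L^2)$. By Cauchy--Schwarz and the fourth moments of the row and column norms, these indices contribute at most $C\|\rho-\rho'\|_{L^1}^{1/2}+o(1)$. The same holds for $\W-\W'$. This proves the last assertion for $q=2$, and interpolation gives the rest.
\end{proof}

By H\"older's inequality, any fixed product of $\G,\W,\W^*$ and $\TH_s$, with at least one factor among the first three, is therefore approximated in $\tn\cdot_2$ by its truncated version. With at least two such factors, the approximation also holds in $\tn\cdot_1$.

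\section{The multiple scattering series and its limit}\label{sec4}

A \emph{vertex function} is a bounded measurable map $V$ from $\X$ to operators on $\HH$ whose average $\overline V(x)=\int V\,dt\,d\mu$ is smooth and compactly supported in $\{|x|<R_0\}$. Given $V_0,\dots,V_m$, we define the \emph{chain}
\[
C_L(\omega,\theta)=\frac1L\sum_{j_0,\dots,j_m}e^{-iL\omega\cdot x_{j_m}}V_m(\xi_{j_m})K(x_{j_m},x_{j_{m-1}})\cdots K(x_{j_1},x_{j_0})V_0(\xi_{j_0})e^{iL\theta\cdot x_{j_0}} .
\]
We call $0,\dots,m$ its \emph{slots}. Let $\overline C_L$ be the same expression with each sum replaced by an integral against $L^2d\xi$, and let $\widetilde C_L=C_L-\overline C_L$. For $V_i=\one_{t\le\rho'(x)}\Theta_{\tau,s}$ we have
\begin{equation}\label{chainid}
\frac{4\pi}L\,\W'^*\TH_s(\G'\TH_s)^m\W'=\frac1{2\pi}\,b(\omega)^*C_L(\omega,\theta)\,b(\theta).
\end{equation}

\subsection{Integration of a slot}
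A \emph{link} is a kernel of the form
\[
\frac{e^{iL|x-y|}}{L|x-y|}\,\alpha_L(x,y),
\]
where $\alpha_L$ has Hilbert--Schmidt values, vanishes for $|x-y|<\varepsilon$, and converges with all derivatives on bounded sets. Its limit $\alpha$ is the \emph{symbol}. A \emph{wave} is a function $e^{iL\theta\cdot x}\beta_L(x,\theta)$, where $\beta_L$ has bounded operator values and converges in the same way to a symbol $\beta$. By \eqref{green}, $K$ is a link with symbol
\begin{equation}\label{symbol}
\alpha(x,y)=\frac1{2\pi}\chi_\varepsilon(x-y)\,b(\omega_{xy})b(\omega_{xy})^*,\qquad\omega_{xy}=\frac{x-y}{|x-y|}.
\end{equation}

\begin{lemma}\label{sp}
Let $K_1,K_2$ be links with symbols $\alpha_1,\alpha_2$, and let $w$ be a wave with symbol $\beta$. Up to uniform errors $O(L^{-\infty})$:
\begin{enumerate}
\item $L^2\int K_1(x,z)\overline V(z)K_2(z,y)\,dz$ is a link with symbol $2\pi i\int_{[y,x]}\alpha_1(x,z)\overline V(z)\alpha_2(z,y)\,dl(z)$;
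\item $L^2\int K_1(x,z)\overline V(z)w(z)\,dz$ is a wave with symbol $2\pi i\int_0^\infty\alpha_1(x,x-r\theta)\,(\overline V\beta)(x-r\theta)\,dr$.
\end{enumerate}
The analogue of (2) holds for a wave $e^{-iL\omega\cdot z}\beta_L$ placed on the left, with the ray $y+r\omega$.
\end{lemma}

\begin{proof}
In (1) the phase $|x-z|+|z-y|$ is smooth on the support of the amplitude, and it is stationary only on the segment $[y,x]$. This requires $|x-y|\ge2\varepsilon$. For $|x-y|\le3\varepsilon/2$, integration by parts therefore gives $O(L^{-\infty})$.

Otherwise we apply stationary phase with parameters \cite[Section 7.7]{Hor} in the two variables transverse to the segment. With $r_1=|x-z|$ and $r_2=|z-y|$, the Hessian is $(r_1^{-1}+r_2^{-1})I_2$. This yields the factor $2\pi i\,r_1r_2/(L|x-y|)$.

In (2) the phase $|x-z|+\theta\cdot z$ is stationary on the ray $z=x-r\theta$, where its transverse Hessian is $r^{-1}I_2$. The last case is identical.
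\end{proof}

Choose $\ell\ge1$ slots $i_1<\dots<i_\ell$ of a chain, and integrate all the others by Lemma \ref{sp}. Dropping the phases and the powers of $L$, and keeping the symbols, we get a function on $\X^\ell$ of the form
\[
\beta^{\rm out}(x_\ell)\,V_{i_\ell}(\xi_\ell)\frac{\alpha_{\ell-1}(x_\ell,x_{\ell-1})}{|x_\ell-x_{\ell-1}|}\cdots\frac{\alpha_1(x_2,x_1)}{|x_2-x_1|}V_{i_1}(\xi_1)\,\beta^{\rm in}(x_1).
\]
Summing over all choices of slots defines a function $z_C(\omega,\theta;\cdot)$ on $\X^*$. There are fewer than $2^{m+1}$ choices, and $|x|^{-2}$ is locally integrable. Hence
\begin{equation}\label{geom}
\Big(\int_{\X^*}\|z_C\|_2^2\Big)^{1/2}\le C^{m+1}\prod_{i=0}^m\sup\|V_i\|\qquad(m\ge1),
\end{equation}
where $C$ depends only on $a,R_0,\rho_0$. For $m=0$ the same bound holds with the operator norm.

\subsection{Gaussian limit of the chains}

\begin{proposition}\label{wick}
Consider finitely many chains, each evaluated at $(\omega,\theta)$ or at $(\omega',\theta)$. All mixed moments of the matrix elements of the $\widetilde C_L$ and of their conjugates are bounded, uniformly in $L$ and in the directions.

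If $\theta,\omega,\omega'$ are linearly independent, these moments converge to those of
\[
\int_{\X^*}z_C(\omega,\theta;\cdot)\,d\mathfrak w\quad\text{and}\quad\int_{\X^*}z_C(\omega',\theta;\cdot)\,d\mathfrak w'
\]
respectively, where $\mathfrak w,\mathfrak w'$ are independent circular complex white noises on $\X^*$. For $m\ge1$, likewise, $\E\|\widetilde C_L\|_2^2$ is uniformly bounded and tends to $\int\|z_C\|_2^2$ when $\omega\ne\pm\theta$.
\end{proposition}

\begin{proof}
By the multivariate Mecke formula \cite[Chapter 4]{LP}, the expectation of a product of chains and conjugate chains is a sum over the partitions of the set of all their slots. The slots of a block carry the same point, which is integrated against $L^2d\xi$. By inclusion--exclusion, replacing every $C_L$ by $\widetilde C_L$ removes exactly the partitions in which some chain consists only of singletons.

Take a remaining partition. Suppose that it has $n$ blocks of size at least two, containing $\ell\ge2n$ slots in total. We call these slots retained, and we integrate the singletons by Lemma \ref{sp}. A chain with $\ell'$ retained slots becomes a product of two waves, $\ell'-1$ links and the factor $L^{-1}$. It thus carries the power $L^{-\ell'}$. A link from a block to itself vanishes. The contribution of the partition is therefore
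\begin{equation}\label{diagram}
L^{2n-\ell}\int_{\X^n}e^{iL\psi(x_1,\dots,x_n)}\gamma_L\,d\xi_1\cdots d\xi_n+O(L^{-\infty}),
\end{equation}
where $\gamma_L$ is uniformly bounded and converges pointwise. This proves the bounds. It also shows that only the case $\ell=2n$, in which all these blocks are pairs, can contribute to the limit.

The phase $\psi$ is a sum over the chains of
\[
\pm\big(\theta\cdot x_{\rm first}+\text{lengths of the links}-\omega\cdot x_{\rm last}\big),
\]
with the minus sign for conjugate chains, and with $\omega'$ in place of $\omega$ where appropriate. It is real analytic on the connected open set of distinct positions. If it is not constant, the image of Lebesgue measure under $\psi$ is absolutely continuous. Then \eqref{diagram} tends to zero by the Riemann--Lebesgue lemma.

Suppose that $\psi$ is constant. The singularity at $x_i=x_j$ shows that the coefficient of each $|x_i-x_j|$ is zero. The coefficients of $\theta,\omega,\omega'$ then vanish at each block. Consider the first retained slot of a chain. The cancellation of $\theta$ forces its partner to be the first retained slot of a chain of the opposite sign.

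Assume that the first $r$ retained slots of these two chains are paired with each other in order. Their earlier links cancel in pairs. The only other terms of $\psi$ that involve the $r$-th block are the two that follow the $r$-th slots. They cannot lead to one of the first $r$ blocks, which are full, so they must cancel each other. Either both chains end there, with the same observation direction, or their next retained slots are paired.

Thus the surviving partitions match each chain with a conjugate chain having the same directions, and pair their retained slots in order. For these partitions $\psi=0$. Summing over the retained slots of a matched pair $C,C'$ gives $\int_{\X^*}z_C\otimes\overline{z_{C'}}$. The sum over the matchings is Wick's formula for the stated Gaussian variables.

For the last assertion, apply the same argument to $\Tr\widetilde C_L^*\widetilde C_L$. Each of the two factors contains a link, and so has Hilbert--Schmidt values.
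\end{proof}

\subsection{Remainders and traces}

\begin{proposition}\label{rem}
There is a constant $C_0$ such that, for all $n\ge1$ and $\Re s>0$,
\begin{equation}\label{rem1}
\limsup_{L\to\infty}\Big(\tn{(\G\TH_s)^n\W}_2+\tn{(\G\TH_s)^n}_2\Big)\le C_0\Big(\frac{C_0}{\Re s}\Big)^n .
\end{equation}
Moreover, for all $\Re s>0$,
\begin{equation}\label{rem2}
L^{-2}\,\E\Tr\big(\RR(s)-\TH_s\big)\longrightarrow0 .
\end{equation}
\end{proposition}

\begin{proof}
By Proposition \ref{schatten}, it suffices to prove \eqref{rem1} for $\G',\W'$, with a constant independent of the truncation. Add two independent random signs $\sigma,\sigma'$ to the type of each point. Take the chain with
\[
V_n=\sigma\one_{t\le\rho'(x)}\operatorname{Id},\qquad V_i=\one_{t\le\rho'(x)}\Theta_{\tau,s}\quad(i<n).
\]
Then $\overline C_L=0$. Averaging over $\sigma$ gives
\[
\tn{(\G'\TH_s)^n\W'}_2^2\le C\iint\E\|C_L(\omega,\theta)\|_2^2\,d\omega\,d\theta .
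\]
If $V_0$ is also multiplied by $\sigma'$, then $\E\|C_L\|_2^2=\tn{(\G'\TH_s)^n}_2^2$. In both cases Proposition \ref{wick} and \eqref{geom} give \eqref{rem1}.

Next we show that $L^{-2}\E\Tr\TH_s(\G\TH_s)^m\to0$ for $m\ge1$. For $m=1$ the trace is zero. For $m\ge2$ we may replace $\G$ by $\G'$. The trace is then a closed chain, which we expand over partitions as before. If all the slots are singletons, integrating all but one leaves a link evaluated on the diagonal, so the contribution is $O(L^{-\infty})$. Otherwise $\ell$ retained slots are joined by $\ell$ links and lie in at most $\ell/2$ blocks, so the contribution is $O(1)$. This proves the claim.

Now use
\begin{equation}\label{neumann}
\RR(s)=\sum_{m<n}\TH_s(\G\TH_s)^m+\RR(s)(\G\TH_s)^n .
\end{equation}
For even $n$, the trace of the last term is at most $\|(\G\TH_s)^{n/2}\|_2^2/\Re s$ in modulus. By \eqref{rem1}, we obtain \eqref{rem2} for $\Re s>C_0$. Finally,
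\[
|\Tr(\RR-\TH_s)|=|\Tr\TH_s\G\RR\G\TH_s|\le(\Re s)^{-3}\|\G\|_2^2 .
\]
The functions in \eqref{rem2} are thus analytic and locally uniformly bounded in $\Re s>0$. Vitali's theorem completes the proof.
\end{proof}

\section{Proof of the main results}\label{sec5}

\subsection{Proof of Theorem \ref{main}}
Unique solvability is contained in Proposition \ref{ward}. Fix a sequence $L\to\infty$. We proceed in five steps.

\medskip\noindent\emph{(1) A closed class of speckle fields.}
Let $\mathfrak B$ be the space of bounded sequences $(f_L)$ of random elements of $L^2(\Sp\times\Sp;\C^{6\times6})$, with the seminorm $\limsup_L(\E\|f_L\|^2)^{1/2}$. Modulo null sequences, it is a Banach space. Let $\mathfrak Z=L^2(\Sp\times\Sp\times\X^*;\C^{6\times6})$.

Let $(f,z)\in\mathfrak B\times\mathfrak Z$, and let $\omega$ be uniform on $\Sp$. Denote by $\nu_{L,\theta}$ the law of $(\omega,f_L(\omega,\theta))$ for a given cluster. Denote by $\nu_\theta$ the law of $(\omega,\int z(\omega,\theta;\cdot)\,d\mathfrak w)$. With $\mathcal W_2$ the quadratic Wasserstein distance, put
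\[
\Delta(f,z)=\limsup_{L\to\infty}\Big[\Big(\int_{\Sp}\E\,\mathcal W_2(\nu_{L,\theta},\nu_\theta)^2\,d\theta\Big)^{1/2}+\|\E f_L\|_{L^2}\Big].
\]
The function $\Delta$ is Lipschitz on $\mathfrak B\times\mathfrak Z$, as one sees by coupling with the same $\omega$ and the same noise. Let $\mathfrak G$ be the closed linear span of the pairs
\begin{equation}\label{gen}
\Big(\tfrac1{2\pi}b(\omega)^*\widetilde C_Lb(\theta),\ \tfrac1{2\pi}b(\omega)^*z_Cb(\theta)\Big)
\end{equation}
over all chains. We claim that $\Delta=0$ on $\mathfrak G$.

It suffices to take a finite linear combination $(f,z)$ of the pairs \eqref{gen}. Fix $\theta$, and test $\nu_{L,\theta}$ against a continuous function of $\omega$ times a polynomial in $f,\overline f$. By Proposition \ref{wick} and dominated convergence in $(\omega,\omega')$, the mean of the result tends to the corresponding integral against $\nu_\theta$, and its variance tends to zero.

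The law $\nu_\theta$ is a mixture of Gaussian laws with bounded covariances, so it is determined by these integrals. Hence $\nu_{L,\theta}\to\nu_\theta$ weakly in probability, and the second moments converge in $L^2$. It follows that $\E\mathcal W_2^2\to0$, boundedly in $\theta$. Proposition \ref{wick} also gives $\E f_L\to0$ almost everywhere and boundedly. The claim follows.

By Proposition \ref{rte}, $\int Z\,d\mathfrak w$ has the law of $\mathcal G$. Convergence in $\mathcal W_2$ implies the convergence of integrals of continuous functions of quadratic growth, and $\E\int\mathcal W_2^2\,d\theta\to0$ provides uniform integrability. The theorem will therefore follow from
\begin{equation}\label{goal}
\mathfrak p(s):=\big(A_L(s)-D_L[Y_s],\ Z_s\big)\in\mathfrak G\qquad\text{at }s=0 .
\end{equation}
We shall use that, by Plancherel's theorem, $\|D_L[Y]\|_{L^2}\le\sqrt2\,\|Y\|_{L^2}$ for every $Y$.

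\medskip\noindent\emph{(2) The terms of the series.}
Expand every propagator $U$ in its Dyson series of ordered line integrals. Let $Y_s^{(m)}$ and $Z_s^{(m)}$ be the parts of $Y_s$ and $Z_s$ that contain exactly $m+1$ factors $\Theta_{\tau,s}$, averaged or not. Put
\[
A_L^{(m)}=\frac{4\pi}L\,\W^*\TH_s(\G\TH_s)^m\W .
\]
We claim that
\begin{equation}\label{term}
\big(A_L^{(m)}-D_L[Y_s^{(m)}],\ Z_s^{(m)}\big)\in\mathfrak G .
\end{equation}

Consider the chain in \eqref{chainid}. By \eqref{symbol} and Lemma \ref{sp}, each integrated slot produces the factor $i\rho'\Lambda\,dl$ along the corresponding segment or ray, where $\Lambda$ is built from $\Theta_{\tau,s}$. Each retained slot produces a factor $F_\tau$. Comparing with \eqref{Z}, we see that $\frac1{2\pi}b^*z_Cb$ is $Z_s^{(m)}$ with two changes: $\rho$ is replaced by $\rho'$, and a factor $\chi_\varepsilon$ is inserted between consecutive slots.

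For the mean part, integrate the slots $0,\dots,m-1$. This gives
\[
\frac1{2\pi}b(\omega)^*\overline C_Lb(\theta)=\frac L{2\pi}\int e^{iL(\theta-\omega)\cdot x}\gamma_L(x,\omega,\theta)\,dx+O(L^{-\infty}),
\]
where $\gamma_L$ is smooth, has compact support in $x$, and converges with its derivatives to some $\gamma$. The right side is $O(L(1+L|\omega-\theta|)^{-10})$.

On $\omega\cdot\theta>1/2$, use as variable the projection $q$ of $L\omega$ onto $\theta^\perp$. Then $L(\theta-\omega)\to-q$ and $L^2d\omega\to dq$. By dominated convergence,
\[
\frac1{2\pi}b^*\overline C_Lb-D_L[Y']\to0\ \text{ in }L^2,\qquad Y'(y,\theta):=\int_\R\gamma(y+r\theta,\theta,\theta)\,dr .
\]
Since $Y_s=\int_\R(\rho\Lambda U_-)(y+r\theta,\theta)\,dr$, the function $Y'$ is $Y_s^{(m)}$ with the same two changes.

The truncated version of the pair \eqref{term} is thus one of the pairs \eqref{gen}. Now remove the truncation. The first components converge in $\mathfrak B$ by Proposition \ref{schatten}, provided that $Y'\to Y_s^{(m)}$ in $L^2$. Along a subsequence, $\rho'\to\rho$ almost everywhere and in $L^1$ on almost every line. Dominated convergence then gives $Y'\to Y_s^{(m)}$ and $\frac1{2\pi}b^*z_Cb\to Z_s^{(m)}$ in $L^2$. This proves \eqref{term}.

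\medskip\noindent\emph{(3) Strong absorption.}
By \eqref{neumann}, \eqref{ward2} and \eqref{rem1},
\[
\Big\|A_L(s)-\sum_{m<n}A_L^{(m)}\Big\|_{\mathfrak B}\le\frac{4\pi C_0}{(\Re s)^{1/2}}\Big(\frac{C_0}{\Re s}\Big)^n .
\]
As in \eqref{geom}, the norms of $Y_s^{(m)}$ and $Z_s^{(m)}$ are at most $(C/\Re s)^{m+1}$. We may therefore sum \eqref{term} when $\Re s$ is large, and we get $\mathfrak p(s)\in\mathfrak G$ for such $s$.

\medskip\noindent\emph{(4) Arbitrary positive absorption.}
By \eqref{ward2}, $\|\T(s)\|_2\le(\Re s)^{-1/2}\|\W\|_2$. Hence $A_L(s)$ is analytic in $\Re s>0$, with locally uniform bounds that do not depend on $L$. It defines an analytic function with values in $\mathfrak B$.

The functions $Y_s$ and $Z_s$ are analytic pointwise. They are locally bounded in $L^2$ by Proposition \ref{rte}, because $\Theta_{\tau,s}$ is passive. Thus $\mathfrak p$ is analytic in $\Re s>0$. Its image in the quotient $(\mathfrak B\times\mathfrak Z)/\mathfrak G$ vanishes for large $\Re s$, and so vanishes identically.

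\medskip\noindent\emph{(5) Removal of the absorption.}
For real $s>0$ we have $\|\Theta_{\tau,s}\|_1\le\|\Theta_\tau\|_1\le C$. By \eqref{rem2},
\[
\limsup_{L\to\infty}L^{-2}\,\E\Tr\Im\RR(s)\le C,
\]
with $C$ independent of $s$. Proposition \ref{remove} then shows that $(A_L(0))$ is bounded and that
\[
\|A_L(0)-A_L(s)\|_{\mathfrak B}\le C\sqrt s .
\]
As $s\downarrow0$, we have $\Theta_{\tau,s}\to\Theta_\tau$ in norm, uniformly in $\tau$. Hence $Y_s\to Y$ in $L^2$, and $Z_s\to Z$ in $L^2$ on the paths of each length. The geometric bound of Proposition \ref{rte} is uniform in $s$, so $Z_s\to Z$ in $\mathfrak Z$. Therefore $\mathfrak p(s)\to\mathfrak p(0)$. Since $\mathfrak G$ is closed, \eqref{goal} holds and the theorem is proved. \qed

\subsection{Proof of Corollary \ref{cor}}
Part (1) follows from Section \ref{app}.

For lossless particles, \eqref{optical} and the first inequality in \eqref{balance} are equalities. The energy that escapes after exactly $\ell$ scatterings is then $\iint\Tr(\mathcal K^{\ell-1}Q_1-\mathcal K^\ell Q_1)$. The sum over $\ell$ is $\iint\Tr Q_1$. The same energy balance along the incident rays shows that this equals $\int_{\theta^\perp}(|v|^2-|U_\infty v|^2)\,dy$, which proves (2).

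In case (3), rotations act isometrically on $\Sp\times\C^{6\times6}$ and preserve the law of the cluster. For the pair $\mathfrak p(0)$, the quantity $\E\mathcal W_2(\nu_{L,\theta},\nu_\theta)^2$ is thus independent of $\theta$. Its integral tends to zero, so it tends to zero for every $\theta$. \qed

\section{Appendix: Penetrable particles and point dipoles}\label{app}

Let $P$ be the orthogonal projector of $\HH$ onto the solutions of $(\mathcal M-1)u=0$ in $B$. These satisfy the Helmholtz equation, so the values of $Pu$ on a compact subset $D$ of $B$ are bounded by $C_D\|u\|$. In particular, $\one_DP$ is Hilbert--Schmidt.

Exciting fields and the range of $b(\omega)$ lie in the range of $P$. So do the columns of $\Gamma(x-\cdot)^*$ for $x\notin\overline B$. Consequently $J=PJP$, and the densities $p$ and $Pp$ radiate the same field outside $\overline B$.

\subsection*{Penetrable particles}
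Let $\eta$ be a bounded $6\times6$ susceptibility supported in $D$, with $\Im\eta\ge0$, so that $p=\eta u$. The hybrid dimer of \cite{CGS} corresponds to $\eta=\operatorname{diag}((\epsilon_r-1)I_3,0)$ on its two components. Assume that the one-particle problem is well posed, in the sense that $1-\eta\Gamma*$ is invertible on $L^2(D)$. Put
\[
\Theta^{\rm vol}=(1-\eta\Gamma*)^{-1}\eta,\qquad\Theta=P\one_D\Theta^{\rm vol}\one_DP .
\]
Then $\Theta$ is of trace class. Its trace norm is uniformly bounded over any family in which $D$ stays in a fixed compact subset of $B$ and $\|\Theta^{\rm vol}\|$ stays bounded. The rotations of finitely many particles form such a family.

If $p=\Theta^{\rm vol}u$ and $u^{\rm tot}=u+\Gamma*p$, then \eqref{green} gives
\[
\Im\langle u,p\rangle=\langle u^{\rm tot},(\Im\eta)u^{\rm tot}\rangle+\langle p,Jp\rangle .
\]
This proves \eqref{passive}, with equality when $\eta$ is Hermitian. In a cluster, the Lippmann--Schwinger equation says that the polarization of each particle is $\Theta^{\rm vol}$ applied to its exciting field. Applying $P$ turns it into \eqref{FL} and does not change the exterior field. Conversely, the exciting fields of a solution of \eqref{FL} determine a solution of the Lippmann--Schwinger equation. So \eqref{FL} is equivalent to the full Maxwell problem.

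\subsection*{Point dipoles}
Let $e:\HH\to\C^6$ be the bounded map $eu=(Pu)(0)$, and put $\Theta=e^*\mathcal Pe$. Then
\[
e\,b(\omega)=\Pi(\omega),\qquad e\,G(x)\,e^*=\Gamma(x),\qquad eJe^*=\frac1{8\pi^2}\int_{\Sp}\Pi(\omega)\,d\omega=\frac1{6\pi}I_6 .
\]
Hence \eqref{FL} is \eqref{dip} with $p_j=e^*q_j$, and \eqref{passive} follows from $\Im\mathcal P\ge\frac1{6\pi}\mathcal P^*\mathcal P$. This condition also gives $\|\mathcal P\|\le6\pi$, so the trace norms are uniformly bounded.

\begin{thebibliography}{99}

\bibitem{AH} S. Agmon and L. H\"ormander, Asymptotic properties of solutions of differential equations with simple characteristics, \emph{J. Analyse Math.} 30 (1976), 1--38.

\bibitem{AZ} H. Ammari and H. Zhang, Effective medium theory for acoustic waves in bubbly fluids near Minnaert resonant frequency, \emph{SIAM J. Math. Anal.} 49 (2017), 3252--3276.

\bibitem{BS} Z. Bai and J. W. Silverstein, \emph{Spectral Analysis of Large Dimensional Random Matrices}, 2nd ed., Springer, 2010.

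\bibitem{CGS} X. Cao, A. Ghandriche and M. Sini, Electromagnetic scattering by a cluster of hybrid dielectric--plasmonic dimers, arXiv:2601.08242 (2026).

\bibitem{CS} X. Cao and M. Sini, The effective permittivity and permeability generated by a cluster of moderately contrasting nanoparticles, \emph{J. Differential Equations} 367 (2023), 549--602.

\bibitem{Chandra} S. Chandrasekhar, \emph{Radiative Transfer}, Oxford University Press, 1950.

\bibitem{Chen} T. Chen, Convergence in higher mean of a random Schr\"odinger to a linear Boltzmann evolution, \emph{Comm. Math. Phys.} 267 (2006), 355--392.

\bibitem{CK} D. Colton and R. Kress, \emph{Inverse Acoustic and Electromagnetic Scattering Theory}, 4th ed., Springer, 2019.

\bibitem{EE} D. Eng and L. Erd\H os, The linear Boltzmann equation as the low density limit of a random Schr\"odinger equation, \emph{Rev. Math. Phys.} 17 (2005), 669--743.

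\bibitem{EY} L. Erd\H os and H.-T. Yau, Linear Boltzmann equation as the weak coupling limit of a random Schr\"odinger equation, \emph{Comm. Pure Appl. Math.} 53 (2000), 667--735.

\bibitem{FOT} R. Figari, E. Orlandi and S. Teta, The Laplacian in regions with many small obstacles: fluctuations around the limit operator, \emph{J. Stat. Phys.} 41 (1985), 465--487.

\bibitem{Foldy} L. L. Foldy, The multiple scattering of waves. I, \emph{Phys. Rev.} 67 (1945), 107--119.

\bibitem{Goodman} J. W. Goodman, \emph{Speckle Phenomena in Optics}, Roberts and Company, 2007.

\bibitem{Hor} L. H\"ormander, \emph{The Analysis of Linear Partial Differential Operators I}, 2nd ed., Springer, 1990.

\bibitem{LP} G. Last and M. Penrose, \emph{Lectures on the Poisson Process}, Cambridge University Press, 2017.

\bibitem{Lax} M. Lax, Multiple scattering of waves, \emph{Rev. Mod. Phys.} 23 (1951), 287--310.

\bibitem{LS} J. Lukkarinen and H. Spohn, Kinetic limit for wave propagation in a random medium, \emph{Arch. Ration. Mech. Anal.} 183 (2007), 93--162.

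\bibitem{MJCFT} L. Mackey, M. I. Jordan, R. Y. Chen, B. Farrell and J. A. Tropp, Matrix concentration inequalities via the method of exchangeable pairs, \emph{Ann. Probab.} 42 (2014), 906--945.

\bibitem{Mik} S. Mikkelsen, Schr\"odinger evolution in a low-density random potential: annealed convergence to solutions of the linear Boltzmann equation, preprint (2023).

\bibitem{Milton} G. W. Milton, Realizability of metamaterials with prescribed electric permittivity and magnetic permeability tensors, \emph{New J. Phys.} 12 (2010), 033035; arXiv:1001.2761.

\bibitem{Mish} M. I. Mishchenko, Vector radiative transfer equation for arbitrarily shaped and arbitrarily oriented particles: a microphysical derivation from statistical electromagnetics, \emph{Appl. Opt.} 41 (2002), 7114--7134.

\bibitem{RPK} L. Ryzhik, G. Papanicolaou and J. B. Keller, Transport equations for elastic and other waves in random media, \emph{Wave Motion} 24 (1996), 327--370.

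\bibitem{SG} S. E. Skipetrov and A. Goetschy, Eigenvalue distributions of large Euclidean random matrices for waves in random media, \emph{J. Phys. A} 44 (2011), 065102.

\bibitem{SS} S. E. Skipetrov and I. M. Sokolov, Absence of Anderson localization of light in a random ensemble of point scatterers, \emph{Phys. Rev. Lett.} 112 (2014), 023905; arXiv:1303.4655.

\bibitem{Spohn} H. Spohn, Derivation of the transport equation for electrons moving through random impurities, \emph{J. Stat. Phys.} 17 (1977), 385--412.

\bibitem{Twersky} V. Twersky, On propagation in random media of discrete scatterers, \emph{Proc. Sympos. Appl. Math.} 16 (1964), 84--116.

\end{thebibliography}
\end{document}
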